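\documentclass[12pt]{amsart}
\usepackage[myheadings]{fullpage}
\usepackage{amsmath,amsthm}

\numberwithin{equation}{section}

\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\inte}{int}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\phi}{\varphi}
\newcommand{\pd}{\partial}
\newcommand{\ep}{\varepsilon}

\begin{document}

\title{Locality of the filling problem for Finsler surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ivanov proved that a Finsler 2-disc with minimal geodesics has the
least Holmes--Thompson area among discs whose boundary distances are at
least as large. We show that, for reversible metrics, the same
statement about fillings of any other topological type holds either for
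all such discs or for none. Hence the Finslerian form of Gromov's
filling area conjecture is equivalent to the two-dimensional case of
Busemann's problem on flat discs in normed spaces, and both follow from
the existence of a single smooth minimal filling. We do not decide
these problems. We prove unconditionally that no Finsler disc is a
minimal filling over the rationals, and that every filling of the
circle of length $2\pi$ has area at least $3\pi/2$.
\end{abstract}

\maketitle

\section{Introduction}

Suppose that a Finsler 2-disc is replaced by another surface with the
same boundary, in such a way that no distance between boundary points
decreases. Can the area go down? If the geodesics of the disc are
shortest paths and the new surface is again a disc, it cannot. This is
the main result of Ivanov's paper \cite{I11}. The argument given there
is planar, and the effect of handles is left open.

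Three well-known problems are instances of this question. For the round
hemisphere and Riemannian competitors it is Gromov's filling area
conjecture \cite{Gromov}. For simple Riemannian discs it is the
two-dimensional case of the minimal filling conjecture of Burago and
Ivanov \cite{BI10,I10}. For discs in normed planes it is the
two-dimensional case of Busemann's problem \cite{Busemann}: does a flat
disc in a normed space minimize the Holmes--Thompson area among
surfaces with the same boundary? According to \cite[\S4]{I10}, the
answer is unknown even when the norm is Euclidean on the plane of the
disc.

The last problem is infinitesimal, whereas the hemisphere is as curved
as minimality of geodesics allows. We prove that, once Finslerian
competitors are admitted, there is nevertheless only one problem here.
The reason is that a small copy of an arbitrary filling of the circle
can be inserted at any point of any Finsler surface, and the change of
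area is, to leading order, the amount by which that copy differs from
a hemisphere. This reduces the problems to one another but does not
solve them.

\subsection{Fillings of a given type}

In this paper all Finsler metrics are reversible, smooth away from the
zero section and strictly convex, as in \cite{I11}. Area means the
Holmes--Thompson area; for a Riemannian metric it is the usual one.
Surfaces are compact and have no closed components. We write $d_\phi$
and $L_\phi$ for the distance and the length defined by a metric $\phi$.
A metric on the disc $D$ has \textit{minimal geodesics} if each geodesic
in the interior of $D$ is a shortest path. We use the following result.

\begin{theorem*}[Ivanov {\cite[Theorem 2]{I11}}]
If $\phi_0$ and $\phi$ are Finsler metrics on $D$, $\phi_0$ has minimal
geodesics, and $d_\phi\ge d_{\phi_0}$ on $\pd D\times\pd D$, then
$\area(D,\phi)\ge\area(D,\phi_0)$.
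\end{theorem*}

Let $d$ be a metric on a closed 1-manifold $S$. A \textit{filling of
degree $k$} of $(S,d)$ is a Finsler surface $(N,\phi)$ together with a
smooth $k$-sheeted covering $\tau:\pd N\to S$ such that
\begin{equation}\label{filling}
 d_\phi(x,y)\ge d(\tau(x),\tau(y))\qquad\text{for all $x,y\in\pd N$}.
\end{equation}
The main case is $k=1$; higher degrees serve to describe chains with
rational coefficients. The \textit{type} of a filling is the pair
$(N,\tau)$ up to diffeomorphisms of $N$ and $S$. If $S$ is a circle and
$k=1$, this is just the topological type of~$N$.

Fix a type $T$ of degree $k$ over the circle. We call a Finsler disc
$(D,\phi_0)$ \textit{$T$-minimal} if every filling of
$(\pd D,d_{\phi_0})$ of type $T$ has area at least
$k\cdot\area(D,\phi_0)$.

By a \textit{flat disc} we mean a region $\Delta$ bounded by an ellipse
in a two-dimensional subspace of a finite-dimensional normed space $V$.
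We call it \textit{$T$-minimal in $V$} if
$\area(F)\ge k\cdot\area(\Delta)$ for every Lipschitz map $F:N\to V$
whose restriction to $\pd N$ is a smooth covering of $\pd\Delta$ of
type~$T$. Here $\area(F)$ is the area of the seminorms pulled back by
$F$. The shape of $\Delta$ is immaterial, because one can add a planar
annulus to both surfaces.

\begin{theorem}\label{main}
For every type $T$, the following statements are equivalent.

{\rm(1)} The round hemisphere is $T$-minimal.

{\rm(2)} Every Finsler disc with minimal geodesics is $T$-minimal.

{\rm(3)} At least one Finsler disc is $T$-minimal.

{\rm(4)} Every flat disc in every finite-dimensional normed space is
$T$-minimal in that space.

{\rm(5)} Statement {\rm(4)} holds for the flat discs whose plane is
Euclidean.
\end{theorem}

For $k=1$, statement (1) is the Finslerian filling area conjecture
studied by Cossarini \cite{Cos}. (He requires equality in
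\eqref{filling}, which makes no difference since a thin collar can be
attached.) He reduced it to a combinatorial question and proved it for
the M\"obius band. Statement (4), for all orientable $N$ and $k=1$, is
the semi-ellipticity of the two-dimensional Holmes--Thompson area over
$\Z$, cf.\ \cite{BI02,BI12}.

The main point of Theorem \ref{main} is the implication
$(3)\Rightarrow(1)$, which we have not found in the literature. The
passage between flat fillings and surfaces in normed spaces follows
Burago and Ivanov \cite{BI02}. The implication $(1)\Rightarrow(2)$
rests on Busemann's construction of projective metrics; in the discrete
model of \cite{Cos} it amounts to extending a family of pseudolines
until every two of them cross, and we claim no novelty for that idea.

\subsection{Minimal fillings}

Call a Finsler surface $(M,\phi_0)$ a \textit{minimal filling} if no
degree one filling of $(\pd M,d_{\phi_0})$ has smaller area. The
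topology of the competitors is now unrestricted.

\begin{theorem}\label{dichotomy}
Either every Finsler disc with minimal geodesics is a minimal filling,
or no Finsler surface at all is a minimal filling. The same alternative
holds if all surfaces are required to be orientable.
\end{theorem}

Thus one example of a minimal filling, of any topology and however
small, would give an affirmative answer to all three problems above.

With rational coefficients the alternative can be decided. Burago and
Ivanov \cite{BI02,BI04} found a normed space containing a planar disc
which does not minimize area among rational polyhedral chains, see also
\cite[\S4]{I10}. Theorem \ref{main} carries this example over to all
metrics at once.

\begin{theorem}\label{rational}
There is a type $T$, with $N$ oriented and $\tau$ preserving
orientation, such that no Finsler disc is $T$-minimal.
\end{theorem}

Note that the same surface $N$ and the same degree serve for all discs,
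Riemannian ones included.

\subsection{A lower bound}

For orientable Riemannian fillings of the circle, the published results
establish Gromov's conjecture in genus at most one
\cite{Gromov,BCIK}, and give lower bounds in arbitrary genus
\cite{BW,CLZ,Zust}. The bound $11\pi^2/20$ of Z\"ust \cite{Zust} holds
for the Benson area of Finsler fillings as well. The Holmes--Thompson
area is at least $2/\pi$ times the Benson area, so in our setting his
result gives $11\pi/10$. We improve this as follows.

\begin{theorem}\label{bound}
Every degree one filling of the circle of length $2\pi$, orientable or
not, has area at least $3\pi/2$.
\end{theorem}

The conjectured value is $2\pi$. The proof is a variant of Besicovitch's
argument with level curves; a related discrete argument is used by
Briggs and Wells \cite{BW}.

Section \ref{sec-rough} collects some facts about smoothing and gluing.
Section \ref{sec-insert} contains the insertion of a filling at a point
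(Proposition \ref{local}). Theorem \ref{bound} is proved in section
\ref{sec-bound}, which is not needed afterwards. Theorems \ref{main},
\ref{dichotomy} and \ref{rational} are proved in section~\ref{sec-main}.

\subsection{Remarks and open questions}

1. We do not know which case of Theorem \ref{dichotomy} occurs. By
Theorem \ref{rational}, an argument that applies equally to rational
chains, such as a calibration, cannot prove Finslerian minimality of any
smooth metric. What is the least degree possible in Theorem
\ref{rational}? The orientable filling problem asks whether it is
greater than~1.

2. The construction of section \ref{sec-insert} produces non-Riemannian
metrics even from Riemannian data. So minimality of the Euclidean disc
among Finsler surfaces implies the Riemannian conjectures, but we obtain
no implication in the opposite direction.

3. Flat 2-discs do minimize the Busemann--Hausdorff area \cite{BI12}.
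This cannot be combined with our construction, because the identity in
Lemma \ref{annulus} is specific to the Holmes--Thompson area.

\section{Rough metrics, gluing and collars}
\label{sec-rough}

Let $\phi$ be a measurable field of seminorms on a surface $M$. Put
$$
 B_x^*=\{u\in T_x^*M: u(v)\le\phi(v)\text{ for all }v\in T_xM\}.
$$
In local coordinates the area is given by
\begin{equation}\label{ht}
 \area(M,\phi)=\frac1\pi\int_M|B_x^*|\,dx ,
\end{equation}
where $|\cdot|$ is the Lebesgue measure. We use the coordinates to
regard wedge products of covectors as numbers. If
$\phi(v)=\int|\alpha(v)|\,d\nu(\alpha)$ for a measure $\nu$ on $T_x^*M$,
then
\begin{equation}\label{zonoid}
 |B_x^*|=2\iint|\alpha\wedge\beta|\,d\nu(\alpha)\,d\nu(\beta).
\end{equation}
For finitely supported $\nu$ this is the formula for the area of a sum
of segments, and the general case follows by approximation.

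\begin{definition}
A \textit{rough metric} on $M$ is an upper semicontinuous function
$\phi:TM\to[0,\infty)$ which is a seminorm on each tangent plane. A
Lipschitz function $f$ on $M$ is \textit{short} if $d_xf\in B_x^*$ for
almost every $x$.

A \textit{rough filling} of $(S,d)$ is a surface $N$ with a rough metric
and a covering $\tau:\pd N\to S$ such that, for every $p\in S$, some
short function $f_p$ vanishes on $\tau^{-1}(p)$ and satisfies
$f_p(y)\ge d(p,\tau(y))$ for all $y\in\pd N$.
\end{definition}

If $(N,\phi,\tau)$ is a filling and $h:S\to\R$ is 1-Lipschitz with
respect to $d$, then
\begin{equation}\label{extend}
 \hat h(x)=\min_{y\in\pd N}\{h(\tau(y))+d_\phi(y,x)\}
\end{equation}
is a short function equal to $h\circ\tau$ on $\pd N$. In particular, a
filling is a rough filling. The converse holds up to a small error.

\begin{lemma}\label{smooth}
For every rough filling $(N,\phi,\tau)$ of $(S,d)$ and every $\delta>0$,
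there is a filling of the same type with area less than
$\area(N,\phi)+\delta$.
\end{lemma}

\begin{proof}
Fix a finite atlas and an auxiliary Riemannian norm $|\cdot|$ on $N$.
Given $j\ge1$ and $x\in N$, choose a smooth strictly convex norm $n_x$
on $T_xN$ with
$$
 \phi+|\cdot|/j\le n_x\le\phi+2|\cdot|/j ,
$$
and extend it with constant coefficients in a chart. By upper
semicontinuity, $n_x\ge\phi$ over some neighborhood $U_x$ of $x$ of
diameter less than $1/j$. Combine finitely many of the $n_x$ by a
partition of unity subordinate to the sets $U_x$. The result is a
Finsler metric $\phi_j\ge\phi$.

The metrics $\phi_j$ are uniformly bounded, and upper semicontinuity
gives $\limsup\phi_j(v)\le\phi(v)$ for every $v\in TN$. Hence
$\phi_j\to\phi$ pointwise, and the areas converge by \eqref{ht} and
dominated convergence. Each function $f_p$ is 1-Lipschitz with respect
to $d_{\phi_j}$. Taking $p=\tau(x)$, we obtain \eqref{filling}
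for~$\phi_j$.
\end{proof}

When two surfaces with rough metrics are glued along boundary circles,
we take the maximum of the two seminorms on the seam. This gives a rough
metric, and the areas add up. A continuous function that is short on
both pieces is short on their union.

Let $A$ be an annulus having $S$ as one of its boundary circles. A
covering $\tau:\pd N\to S$ of degree $k$ extends to a covering
$\tilde A\to A$. By \textit{attaching $A$ to $N$} we mean gluing
$\tilde A$ to $N$ along $\pd N$; metrics and functions on $A$ are lifted
to $\tilde A$. This operation does not change the type, and it adds
$k\cdot\area(A)$ to the area.

\begin{lemma}\label{glue}
Let $(M,\phi_0)$ be a Finsler surface, $D'$ a smooth closed disc in its
interior, and $(N,\phi,\tau)$ a filling of $(\pd D',d_{\phi_0})$ of
degree $k$. If $k>1$, assume that $M$ is a disc. Then attaching
$M\setminus\inte D'$ to $N$ gives a rough filling of
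$(\pd M,d_{\phi_0})$ with area
$$
 \area(N,\phi)+k\bigl(\area(M,\phi_0)-\area(D',\phi_0)\bigr).
$$
\end{lemma}

\begin{proof}
For $p\in\pd M$, let $f_p=d_{\phi_0}(p,\cdot)$ on $M\setminus\inte D'$,
and extend this function from $\pd D'$ to $N$ by \eqref{extend}.
\end{proof}

\begin{lemma}\label{collar}
Let $(D,\phi_0)$ be a Finsler disc, $(N,\phi)$ a Finsler surface and
$\tau:\pd N\to\pd D$ a smooth covering of degree $k$. Suppose that
$\delta>0$ and
$$
 d_\phi(x,y)\ge d_{\phi_0}(\tau(x),\tau(y))-\delta
 \qquad\text{for all $x,y\in\pd N$}.
$$
Then $(\pd D,d_{\phi_0})$ has a filling of type $(N,\tau)$ with area at
most
$$
 \area(N,\phi)+2\delta\bigl(L_\phi(\pd N)+kL_{\phi_0}(\pd D)\bigr).
$$
\end{lemma}

\begin{proof}
Let $\rho$ be the sum of the length elements $\phi$ and $\tau^*\phi_0$
on $\pd N$. Glue to $N$ the collar $\pd N\times[0,\delta]$ with the
rough metric $\rho+|dt|$. The area of the collar is
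$\frac4\pi\delta\,(L_\phi(\pd N)+kL_{\phi_0}(\pd D))$.

For $p\in\pd D$ put $h=d_{\phi_0}(p,\cdot)$ and define $\hat h$ on $N$
by \eqref{extend}. This function is short, and
$h\circ\tau-\delta\le\hat h\le h\circ\tau$ on $\pd N$. Extend it to the
collar by linear interpolation in $t$ between $\hat h$ and $h\circ\tau$.
The derivative of the extension is bounded by $\rho$ along $\pd N$ and
by 1 along $t$, so it is short. We have obtained a rough filling. Since
$4/\pi<2$, Lemma \ref{smooth} completes the proof.
\end{proof}

\section{Inserting a filling at a point}
\label{sec-insert}

We begin with a normed plane. By Crofton's formula, its length is the
number of intersections with lines, integrated with respect to a
suitable measure. We delete the lines passing within distance $\ep$ of
the origin, and join their ends to the origin by radial segments. After
this change the deleted lines meet each other only at the origin, and
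a filling of the circle can be put there in place of their crossings.
This way of thinking about area is borrowed from \cite{Cos}; the proof
below uses only \eqref{zonoid}.

Let $\|\cdot\|$ be a smooth strictly convex norm on $\R^2$, and let
$|\cdot|$ be the Euclidean norm. Put
$\xi_\theta(x)=x_1\cos\theta+x_2\sin\theta$. Then
\begin{equation}\label{crofton}
 \|v\|=\int_0^\pi|\xi_\theta(v)|\,\sigma(\theta)\,d\theta
\end{equation}
for a smooth positive $\pi$-periodic function $\sigma$. Indeed, if
$h(\theta)=\|(\cos\theta,\sin\theta)\|$, one takes
$\sigma(\theta)=\frac12(h+h'')(\theta+\frac\pi2)$. We write
$d\sigma=\sigma(\theta)\,d\theta$; all integrals with respect to
$d\sigma$ are over $[0,\pi]$.

Let $D=\{|x|\le1\}$, $S=\pd D$ and $0<\ep<1$. Split $\xi_\theta$ into
two parts:
$$
 c_\theta=\max\{-\ep,\min\{\xi_\theta,\ep\}\},
 \qquad u_\theta=\xi_\theta-c_\theta .
$$
Almost everywhere, one of the covectors $dc_\theta$, $du_\theta$ equals
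$\xi_\theta$ and the other is zero. Every $u_\theta$ vanishes on the
disc $\{|x|\le\ep\}$ and is monotone along every straight line.

Let $\psi$ be the polar angle. Define a length element
$\rho(\psi)|d\psi|$ on $S$ by
\begin{equation}\label{rho}
 \rho(\psi)\,|d\psi|=\int\bigl|d(c_\theta|_S)\bigr|\,d\sigma(\theta).
\end{equation}
Explicitly, $\rho(\psi)=\int_{-\ep}^{\ep}\sigma(\psi+\arccos s)\,ds$, so
$\rho$ is smooth and positive. Denote the corresponding distance on $S$
by $d_\rho$. The total variation of $c_\theta$ on $S$ is $4\ep$, hence
$(S,d_\rho)$ is a circle of length $2m$, where
$$
 m=2\ep\int d\sigma .
$$
On the annulus $A=\{\ep\le|x|\le1\}$ consider the continuous rough
metric
\begin{equation}\label{phiA}
 \phi_A(x,v)=\int_{\{\theta\,:\,|\xi_\theta(x)|>\ep\}}
 |\xi_\theta(v)|\,d\sigma(\theta)+\rho(\psi(x))\,|d\psi(v)| .
\end{equation}
Its first term is $\int|du_\theta(v)|\,d\sigma(\theta)$.

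\begin{lemma}\label{annulus}
There is a constant $C$ depending only on the norm such that
$$
 \area(A,\phi_A)\le\area(D,\|\cdot\|)-\frac2\pi\,m^2(1-C\ep).
$$
More precisely, $\area(A,\phi_A)=\area(D,\|\cdot\|)-\frac2\pi I_{cc}$,
where $I_{cc}$ is defined below.
\end{lemma}

\begin{proof}
Put
$$
 I_{uc}=\iint\Bigl(\int_D|du_\theta\wedge dc_\eta|\Bigr)
 \,d\sigma(\theta)\,d\sigma(\eta),
$$
and define $I_{uu}$ and $I_{cc}$ in the same way. Applying
\eqref{zonoid} to \eqref{crofton} and \eqref{phiA}, we get
\begin{align*}
 \pi\area(D,\|\cdot\|)&=2I_{uu}+4I_{uc}+2I_{cc},\\
 \pi\area(A,\phi_A)&=2I_{uu}+4J,
 \qquad
 J=\int\Bigl(\int_A|du_\theta\wedge\rho\,d\psi|\Bigr)\,d\sigma(\theta).
\end{align*}
In the second line we used that $u_\theta=0$ on $D\setminus A$.

We claim that $J=I_{uc}$. For $|t|<\ep$, let $p_{\eta,t}$ and
$q_{\eta,t}$ be the ends of the chord $D\cap\{\xi_\eta=t\}$. Since
$u_\theta$ is monotone along this chord, the coarea formula gives
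$$
 \int_D|du_\theta\wedge dc_\eta|
 =\int_{-\ep}^\ep|u_\theta(p_{\eta,t})-u_\theta(q_{\eta,t})|\,dt .
$$
The midpoint of the chord lies in $\{|x|\le\ep\}$, where $u_\theta$
vanishes. So the last integrand equals
$|u_\theta(p_{\eta,t})|+|u_\theta(q_{\eta,t})|$, and therefore
$$
 \int_D|du_\theta\wedge dc_\eta|=\int_S|u_\theta|\,|dc_\eta| .
$$
On the other hand, $u_\theta$ is monotone along each radius of $A$ and
vanishes at its inner end. Together with \eqref{rho}, this yields
$$
 \int_A|du_\theta\wedge\rho\,d\psi|=\int_S|u_\theta|\,\rho\,|d\psi|
 =\int\Bigl(\int_S|u_\theta|\,|dc_\eta|\Bigr)\,d\sigma(\eta).
$$
The claim follows, and with it the identity of the lemma.

It remains to estimate $I_{cc}$. Let $\alpha\in[0,\pi/2]$ be the angle
between the lines $\ker\xi_\theta$ and $\ker\xi_\eta$. If
$\sin(\alpha/2)\ge\ep$, the rhombus
$\{|\xi_\theta|\le\ep,\ |\xi_\eta|\le\ep\}$ lies in $D$. The map
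$(\xi_\theta,\xi_\eta)$ takes it bijectively onto $[-\ep,\ep]^2$, so
$\int_D|dc_\theta\wedge dc_\eta|=4\ep^2$. For each $\theta$, the
remaining values of $\eta$ form a set of length at most $2\pi\ep$.
Hence $I_{cc}\ge m^2(1-C\ep)$ with $C=2\pi\max\sigma/\int d\sigma$.
\end{proof}

\begin{lemma}\label{dominate}
Let $(N,\phi,\tau)$ be a filling of $(S,d_\rho)$. Identify $S$ with the
inner boundary of $A$ by the polar angle, and attach $(A,\phi_A)$
to~$N$. The result is a rough filling of the outer boundary with the
metric $\|p-q\|$.
\end{lemma}

\begin{proof}
Let $p$ be a point of the outer boundary. For $x\in A$ put
$$
 f_p(x)=\int|u_\theta(x)-u_\theta(p)|\,d\sigma(\theta)
 +d_\rho(p,x/|x|).
$$
The derivatives of the two summands are bounded by the two terms of
\eqref{phiA}, so $f_p$ is short. On the inner boundary the first summand
is constant and the second is 1-Lipschitz with respect to $d_\rho$.
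Hence \eqref{extend} extends $f_p$ to a short function on~$N$.

Clearly $f_p(p)=0$. If $q$ is another point of the outer boundary, then
\eqref{rho} implies
$d_\rho(p,q)\ge\int|c_\theta(q)-c_\theta(p)|\,d\sigma(\theta)$. Thus
$$
 f_p(q)\ge\int\bigl(|u_\theta(q)-u_\theta(p)|
 +|c_\theta(q)-c_\theta(p)|\bigr)\,d\sigma(\theta)\ge\|q-p\|
$$
by \eqref{crofton}.
\end{proof}

\begin{prop}\label{local}
Suppose that the round hemisphere is not $T$-minimal, where $T=(N,\tau)$
has degree $k$. Let $(M,\phi_0)$ be a Finsler surface, and assume that
$M$ is a disc if $k>1$. Then $(\pd M,d_{\phi_0})$ has a filling of
degree $k$ with area less than $k\cdot\area(M,\phi_0)$, obtained by
attaching to $N$ the complement of a small disc in $M$. If $M$ is a
disc, this filling has type~$T$.
\end{prop}

\begin{proof}
By assumption, the circle of length $2\pi$ has a filling of type $T$
with area $2\pi k\kappa$, where $\kappa<1$. Choose coordinates centered
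at an interior point $o\in M$, and apply the above construction to the
norm $\|\cdot\|=\phi_0|_{T_oM}$.

After rescaling by $m/\pi$, the given filling becomes a filling of
$(S,d_\rho)$ with area $k\kappa\cdot\frac2\pi m^2$. By Lemmas
\ref{annulus} and \ref{dominate}, the boundary of $(D,\|\cdot\|)$ has a
rough filling of type $T$ with area at most
$$
 k\Bigl(\area(D,\|\cdot\|)-\frac2\pi\,m^2(1-\kappa-C\ep)\Bigr).
$$
Fix $\ep$ with $C\ep<1-\kappa$ and apply Lemma \ref{smooth}. We obtain
a constant $c>0$ and a filling of type $T$ with area at most
$(1-c)k\area(D,\|\cdot\|)$. By scaling, the same is true, with the same
$c$, for every disc $D_r=\{|x|\le r\}$.

Choose $\lambda>1$ with $\lambda^4(1-c)<1$, and then $r$ so small that
$$
 \lambda^{-1}\|\cdot\|\le\phi_0\le\lambda\|\cdot\|\qquad\text{on $D_r$}.
$$
Multiply the metric of the filling constructed for $D_r$ by $\lambda$.
Since $d_{\phi_0}(p,q)\le\lambda\|p-q\|$ for $p,q\in D_r$, the result
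is a filling of $(\pd D_r,d_{\phi_0})$. Its area is at most
$$
 \lambda^2(1-c)k\area(D_r,\|\cdot\|)
 \le\lambda^4(1-c)k\area(D_r,\phi_0)<k\area(D_r,\phi_0).
$$
Lemmas \ref{glue} and \ref{smooth} now give the required filling.
\end{proof}

\section{Proof of the lower bound}
\label{sec-bound}

Here we prove Theorem \ref{bound}. Let $(N,\phi)$ be a filling of
$S=\R/2\pi\Z=\pd N$, and let $\delta>0$ be small. Extend the distance
functions of the points $0$ and $\pi/2$ of $S$ by \eqref{extend}, and
smooth the extensions. This gives smooth functions $f$ and $g$ on $N$
which differ on $S$ from these distance functions by less than $\delta$,
and which satisfy $d_xf,\,d_xg\in(1+\delta)B_x^*$ for all $x$. Put
$a=\frac12(f+g)$ and $b=\frac12(f-g)$.

For a covector $\alpha$, define a vector $\alpha^\perp$ by
$u(\alpha^\perp)=u\wedge\alpha$. The mixed area of $B_x^*$ and the
segment $[-\alpha,\alpha]$ equals $2\phi(\alpha^\perp)$. The
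parallelogram $[-da,da]+[-db,db]$ has vertices $\pm df$, $\pm dg$, so it
lies in $(1+\delta)B^*_x$. Since mixed area is additive and monotone,
$$
 2\phi(da^\perp)+2\phi(db^\perp)\le(1+\delta)|B_x^*| .
$$
By the coarea formula and \eqref{ht}, it follows that
\begin{equation}\label{levels}
 \int_\R\bigl(L_\phi(a^{-1}(t))+L_\phi(b^{-1}(t))\bigr)\,dt
 \le(1+\delta)\,\frac\pi2\,\area(N,\phi).
\end{equation}

On $S$, the function $a$ is within $\delta$ of the piecewise linear
function $a_0$ that equals $\pi/4$ on $[0,\pi/2]$, equals $3\pi/4$ on
$[\pi,3\pi/2]$, and has slope $\pm1$ on the other two arcs. Let
$t=\pi/4+s$ be a regular value of $a$ and of $a|_S$, where
$\delta<s<\pi/2-\delta$. Then $a^{-1}(t)$ is a compact 1-manifold. Its
endpoints lie in the $\delta$-neighborhoods of the points $\pi/2+s$ and
$-s$ of $S$, and each of the two neighborhoods contains an odd number
of them. Hence some component of $a^{-1}(t)$ joins the two
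neighborhoods, and \eqref{filling} gives
$$
 L_\phi(a^{-1}(t))\ge
 \min\Bigl\{\frac\pi2+2s,\ \frac{3\pi}2-2s\Bigr\}-2\delta .
$$
The integral of this minimum over $0<s<\pi/2$ is $3\pi^2/8$.

On $S$, the function $b$ is within $\delta$ of
$a_0(\,\cdot+\pi/2)-\pi/2$, so the same estimate holds for its level
curves. Letting $\delta\to0$ in \eqref{levels}, we obtain
$\frac{3\pi^2}4\le\frac\pi2\area(N,\phi)$. This proves
Theorem~\ref{bound}.

\section{Proof of Theorem \ref{main}}
\label{sec-main}

The implications $(2)\Rightarrow(3)$ and $(4)\Rightarrow(5)$ are
trivial, and $(3)\Rightarrow(1)$ follows from Proposition \ref{local}.
It remains to prove $(1)\Rightarrow(2)$, $(2)\Rightarrow(4)$ and
$(5)\Rightarrow(3)$. As before, $k$ is the degree of~$T$.

\subsection*{From the hemisphere to all discs}

Let $\mu$ be a measure with a smooth positive density on the space of
great circles of $S^2$, and let $m$ be its total mass. Busemann's
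construction associates to $\mu$ a Finsler metric $\phi_\mu$ on $S^2$
such that
\begin{equation}\label{busemann}
 L_{\phi_\mu}(\gamma)=\int\#(\gamma\cap\ell)\,d\mu(\ell)
\end{equation}
for every piecewise smooth curve $\gamma$, cf.\ \cite{Alvarez}. On each
tangent plane it is a norm of the form \eqref{crofton}, with $\sigma$
given by the density of $\mu$ on the circles through the point.

By \eqref{busemann}, arcs of great circles not exceeding a semicircle
are shortest paths, and $d_{\phi_\mu}(p,q)$ is the measure of the set
of great circles separating $p$ from $q$. Hence a closed hemisphere $H$
is a disc with minimal geodesics, and its boundary distance is the
intrinsic distance of a circle of length $2m$. The round hemisphere of
radius $m/\pi$ has the same properties, so Ivanov's theorem, applied in
both directions, gives
\begin{equation}\label{areaH}
 \area(H,\phi_\mu)=\frac2\pi\,m^2 .
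\end{equation}

Fix a closed spherical cap $K$ in the interior of $H$. The next lemma
approximates the boundary distances of a given disc by those of $K$. For
simple metrics an exact realization by a projective metric goes back to
Arcostanzo \cite{Arcostanzo}; the weights used below are the standard
ones for circular decomposable metrics \cite{CF}.

\begin{lemma}\label{cap}
Let $(D,\phi_0)$ be a Finsler disc, and identify $\pd D$ with $\pd K$ by
a diffeomorphism. For every $\delta>0$ there is a measure $\mu$ as above
such that $|d_{\phi_\mu}-d_{\phi_0}|\le9\delta$ on $\pd K\times\pd K$
and $L_{\phi_\mu}(\pd K)\le L_{\phi_0}(\pd D)+2\delta$.
\end{lemma}

\begin{proof}
Choose cyclically ordered points $p_1,\dots,p_n$ dividing $\pd D$ into
open arcs $I_i=(p_i,p_{i+1})$ of $\phi_0$-length at most $\delta$;
indices are taken modulo $n$. Write $d_{i,j}=d_{\phi_0}(p_i,p_j)$, and
for $i\ne j$ put
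$$
 a_{ij}=a_{ji}
 =\tfrac12\,(d_{i,j}+d_{i+1,j+1}-d_{i+1,j}-d_{i,j+1}).
$$
A shortest path from $p_i$ to $p_j$ meets a shortest path from $p_{i+1}$
to $p_{j+1}$. The triangle inequality at a common point shows that
$a_{ij}\ge0$. For $r<s<r+n$ the following sum telescopes:
\begin{equation}\label{splits}
 \sum_{i=r}^{s-1}\ \sum_{j=s}^{r+n-1}a_{ij}=d_{r,s}.
\end{equation}

For each unordered pair $\{i,j\}$, choose a smooth nonnegative measure
of mass $a_{ij}$ supported on the great circles that meet both $I_i$ and
$I_j$. Let $\mu$ be the sum of these measures and of the uniform measure
of mass $\delta$. A great circle meets $\pd K$ in at most two points, so
\eqref{splits} implies that
$$
 d_{r,s}\le d_{\phi_\mu}(p_r,p_s)\le d_{r,s}+\delta .
$$
By \eqref{busemann} and \eqref{splits} with $s=r+1$, each arc $I_r$ has
$\phi_\mu$-length at most $d_{r,r+1}+2\delta\le3\delta$, and
$L_{\phi_\mu}(\pd K)\le\sum_r d_{r,r+1}+2\delta$. Finally, moving two
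points of $\pd K$ to endpoints of their arcs changes their
$\phi_\mu$-distance by at most $6\delta$ and their $\phi_0$-distance by
at most $2\delta$.
\end{proof}

Assume (1). Let $(D,\phi_0)$ have minimal geodesics, and let
$(N,\phi,\tau)$ be a filling of its boundary of type $T$. Take $\mu$
from Lemma \ref{cap}. Below, the constants in $O(\delta)$ depend only on
$k$, $L_\phi(\pd N)$ and $L_{\phi_0}(\pd D)$. Since $K$ is convex,
distances in $K$ agree with those in~$H$.

By Lemma \ref{collar}, $(\pd K,d_{\phi_\mu})$ has a filling of type $T$
with area at most $\area(N,\phi)+O(\delta)$. By Lemmas \ref{glue} and
\ref{smooth}, the circle $\pd H$ of length $2m$ has a filling of type
$T$ with area at most
$$
 \area(N,\phi)+k\bigl(\area(H,\phi_\mu)-\area(K,\phi_\mu)\bigr)+O(\delta).
$$
Statement (1), rescaled, says that this is at least
$k\cdot\frac2\pi m^2$. In view of \eqref{areaH},
$$
 \area(N,\phi)\ge k\area(K,\phi_\mu)-O(\delta).
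$$
Lemma \ref{collar} also turns $(K,\phi_\mu)$ into a filling of
$(\pd D,d_{\phi_0})$ by a disc, at the cost $O(\delta)$. So Ivanov's
theorem gives
$$
 \area(K,\phi_\mu)\ge\area(D,\phi_0)-O(\delta).
$$
Letting $\delta\to0$, we conclude that
$\area(N,\phi)\ge k\area(D,\phi_0)$. This proves (2).

\subsection*{Flat discs}

Assume (2). Let $\Delta$ be a flat disc in $(V,\|\cdot\|)$, and let
$F:N\to V$ be a Lipschitz map whose boundary restriction is a smooth
covering of $\pd\Delta$ of type $T$. Choose smooth maps $F_j:N\to V$
with uniformly bounded derivatives such that $F_j\to F$ uniformly and
$dF_j\to dF$ almost everywhere. Then $\area(F_j)\to\area(F)$. Extend
$F_j$ over a collar by the linear homotopy from $F_j|_{\pd N}$ to
$F|_{\pd N}$. The added area tends to zero.

The seminorms pulled back by the extended map $G_j$ form a rough metric
for which the functions $\|G_j-p\|$, $p\in\pd\Delta$, are short. Hence
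they define a rough filling of the boundary of $(\Delta,\|\cdot\|')$,
where $\|\cdot\|'\le\|\cdot\|$ is any smooth strictly convex norm on the
plane of $\Delta$. This disc has minimal geodesics, so (2) and Lemma
\ref{smooth} yield $\area(F)\ge k\area(\Delta,\|\cdot\|')$. Letting
$\|\cdot\|'$ tend to $\|\cdot\|$ we obtain (4).

Now assume (5). We show that the Euclidean unit disc $D$ is $T$-minimal.
Let $(N,\phi,\tau)$ be a filling of its boundary of type $T$. For
$n\ge2$ define $P:\R^2\to\R^n$ by
$P=(\xi_{\pi/n},\xi_{2\pi/n},\dots,\xi_\pi)$, and put
$c_n=\cos(\pi/2n)$. Then
$$
 c_n|x|\le\|Px\|_\infty\le|x| .
$$
Extending the coordinates of $P\circ\tau$ by \eqref{extend}, we get a
map $F:N\to\R^n$ which is 1-Lipschitz for the norm $\|\cdot\|_\infty$.

Let $V$ be $\R^n$ with the norm whose unit ball is the convex hull of
the cube $[-1,1]^n$ and the ellipse $E=P(c_n^{-1}D)$. This norm does not
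exceed $\|\cdot\|_\infty$, so $\area(F)\le\area(N,\phi)$ in $V$. The
section of the cube by the plane $P(\R^2)$ is contained in $E$.
Therefore the section of the unit ball of $V$ by this plane is exactly
$E$, and $P(D)$ is a Euclidean disc of radius $c_n$ in $V$. By (5),
$$
 \area(N,\phi)\ge\area(F)\ge k\pi c_n^2 .
$$
Letting $n\to\infty$ we obtain (3). Theorem \ref{main} is proved.

\subsection*{Proof of Theorem \ref{dichotomy}}

Suppose that some disc with minimal geodesics is not a minimal filling,
and let $T$ be the type of a degree one filling with smaller area. By
Theorem \ref{main}, the hemisphere is not $T$-minimal. Proposition
\ref{local} then shows that no Finsler surface $M$ is a minimal filling.
If both $M$ and the surface of type $T$ are orientable, so is the
competitor given by that proposition.

\subsection*{Proof of Theorem \ref{rational}}

By the result of Burago and Ivanov quoted in the introduction, there are
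a finite-dimensional normed space $V$, a planar polygonal disc
$\Delta_0\subset V$, and a rational polyhedral 2-chain with boundary
$\pd\Delta_0$ whose area is less than $\area(\Delta_0)$. Clearing
denominators, we get an integer $k\ge1$ and an integral simplicial chain
with boundary $k\cdot\pd\Delta_0$ and area less than
$k\area(\Delta_0)$.

Take as many copies of each triangle as the absolute value of its
coefficient, oriented according to the sign. Glue oppositely oriented
copies of the same edge in pairs for as long as possible, and discard
closed components. This produces an oriented surface with a piecewise
linear map to $V$ of area less than $k\area(\Delta_0)$. The unglued
edges are $k$ positively oriented copies of each edge of $\pd\Delta_0$,
so the boundary map is an orientation-preserving covering of degree~$k$.

Let $\Delta$ be a flat disc containing $\Delta_0$ in its interior.
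Attach the annulus $\Delta\setminus\inte\Delta_0$, parameterized
smoothly along $\pd\Delta$. We obtain a Lipschitz map of area less than
$k\area(\Delta)$ whose boundary restriction is a smooth covering of
$\pd\Delta$. For its type $T$, statement (4) of Theorem \ref{main}
fails. Hence statement (3) fails too, that is, no Finsler disc is
$T$-minimal.

\end{document}
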